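# Vector fields on spheres over an arbitrary field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the number of independent algebraic vector fields on the sphere $x_1^2+\dots+x_N^2=1$ over a field $k$ is governed by the classical mod 2 Adams spectral sequence, at a page determined by the level of $k$. The criterion is exact whenever $N$ is not a power of 2, and in most cases when it is. Each doubling of the level roughly halves the number of vector fields, until the Radon–Hurwitz bound is reached. We also determine all parallelizable spheres over every field of characteristic $\ne2$.

## 1. Introduction

Let $k$ be a field of characteristic $\neq2$, let $N\ge3$, and let $S^{N-1}_k\subset\mathbb A^N_k$ be the quadric $\sum x_i^2=1$. Its *span* is the maximal number of everywhere independent vector fields, that is, the largest rank of a trivial summand of its tangent bundle.

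The *level* $s(k)$ is the least number of squares with sum $-1$. By Pfister it is infinite or a power of 2, and every power of 2 occurs [Lam]. Throughout we write
$$N=2^j\cdot(\text{odd}),\qquad 2^{m-1}<N\le 2^m,\qquad s(k)=2^{m+e}.$$
If $j=4a+b$ with $0\le b\le3$, the Radon–Hurwitz number is $RH(N)=8a+2^b$.

### Previous results

* The Hurwitz–Radon matrices have integer entries, so the span is always at least $RH(N)-1$. Adams [A1] proved equality over $\mathbb R$. Equality follows for all formally real fields, which is the case $e=\infty$.
* Ananyevskiy and Levine [AL], answering a question of Zannier, proved that for odd $N$ the span is positive if and only if $e\le0$.
* Ananyevskiy and Fasel [AF, Theorems 2 and 3] proved results on general affine quadrics. These imply that $S_k^{N-1}$ is parallelizable if $e\le0$, and that the converse holds if $4\nmid N$. They ask for the maximal number of independent vector fields on an affine quadric, and describe this question as wide open.

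For spheres, the remaining case is $N$ even and $1\le e<\infty$. Such fields have characteristic zero and no real embedding. To my knowledge, no nontrivial upper bound on the span was known there when $4\mid N$, nor any lower bound beyond Radon–Hurwitz.

### New results

For $1\le r\le N$ let
$$\partial_{N,r}\colon S^{N-2}\to \mathbb{RP}^{N-2}/\mathbb{RP}^{N-r-1}$$
be the stable attaching map of the top cell of $\mathbb{RP}^{N-1}/\mathbb{RP}^{N-r-1}$. Adams's theorem says that $\partial_{N,r}=0$ if and only if $r\le RH(N)$. For $e\ge1$ define
$$\sigma_e(N)=\max\{r\le N:\ \partial_{N,r}\text{ has mod 2 Adams filtration}>e\}.$$
The zero map has infinite filtration.

**Theorem A.** *Let $1\le e<\infty$. If $N$ is not a power of 2, then*
$$\operatorname{span}S^{N-1}_k=\sigma_e(N)-1 .$$
*If $N$ is a power of 2, then $\min(\sigma_e(N),N/2)\le 1+\operatorname{span}S^{N-1}_k\le\sigma_e(N)$.*

**Theorem B.** *Put $\mu=\max(RH(N),2^{j-e+1})$.*

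1. *$\sigma_1(N)=2^j$, and $\sigma_2(N)=2^{j-1}+1$ if $j\ge4$.*
2. *$\mu\le\sigma_e(N)\le5\mu$ for all $e\geq 1$.*
3. *$\sigma_e(N)\le2^{j-e+1}+2e-2$ if $2e\le2^{j-e}$.*
4. *$\sigma_e(N)=RH(N)$ if $e\ge j$ or $j\le3$.*

**Theorem C.** *Let $n\ge1$ and let $k$ be any field of characteristic $\ne2$. Then $S^n_k$ is parallelizable if and only if $n\in\{1,3,7\}$ or $s(k)\le2n+1$.*

Thus Adams's bound holds for $S^{N-1}_k$ whenever $s(k)\ge2^{m+\max(j,1)}$. But it fails for many spheres that are not parallelizable. For example:

| $s(k)$ | $\le64$ | $128$ | $256$ | $512$ | $\ge4096$ |
|---|---|---|---|---|---|
| span of $S^{47}_k$ | 47 | 15 | 8 | 8 | 8 |
| span of $S^{95}_k$ | 95 | 95 | 31 | 16 | 9 |

**What is not proved.** Theorems A and B, with the Radon–Hurwitz bound, give $\operatorname{span}=\sigma_e(N)-1$ except possibly in these cases:

* $N=2^m\ge16$ and $e=1$. Here the span lies between $N/2-1$ and $N-2$.
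* $N=2^m\ge32$ and $e=2$, or $N=32$ and $e\in\{3,4\}$. Here the two bounds in Theorem A differ by at most one.

For $j\ge5$ and $3\le e<j$ we estimate $\sigma_e(N)$ but give no closed formula.

**Method.** We use Vishik's isotropic localization [V], which kills the Pfister quadric of $2^m$ squares. Tanania [T] showed that over $\mathbb R$, killing all these quadrics turns cellular motivic spectra into $\mathbb F_2$-synthetic spectra, with $\rho=[-1]$ as the deformation parameter. Our main tool, Theorem 3.1, is a counterpart in a range of degrees for every field of finite level $s(k)>2^m$. It says that a class dies over $k$ exactly when its real realization has Adams filtration $>e$.

Section 4 shows that the vector field problem is equivalent, in a range, to its isotropic stabilization. This adapts the classical approach of James and Atiyah and uses the Freudenthal theorem of Asok, Bachmann and Hopkins [ABH]. Gant and Williams [GW] earlier applied that theorem to Stiefel varieties. Section 5 is pure topology.

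### Conventions

From now on fields have characteristic zero, and $m\ge2$ is fixed. For $Z\in\mathrm{SH}(k)$ put
$$\pi_n(Z)_w=[S^n,Z\wedge\mathbb G_m^{\wedge w}].$$
Connectivity refers to Morel's homotopy $t$-structure, so $S^{p,q}$ is $(p-q)$-connective. For $Y$ smooth, $Y_+$ is $0$-connective and dualizable, and its dual $D(Y_+)$ is $(-\dim Y)$-connective. We have $\pi_0(\mathbf 1)_*=K^{MW}_*(k)$ [Mo].

Real realization $Z\mapsto Z^{\mathbb R}$ is a symmetric monoidal, colimit-preserving functor on $\mathrm{SH}(\mathbb Q)$. It sends $\mathbb G_m$ to $S^0$, $\rho$ to $1$, and $\mathrm{MGL}$ to $\mathrm{MO}$.

## 2. The isotropic sphere

Let $Q$ be the projective quadric of the form $\varphi=\sum_{i=1}^{2^m}x_i^2$. Let $\mathcal X$ be its Čech nerve, and put
$$\mathbb I=\operatorname{cofib}(\mathcal X_+\to\mathbf 1).$$
This is an idempotent commutative ring spectrum, defined over $\mathbb Q$, and $\mathbb I^{\mathbb R}=S^0$. It has an exhaustive filtration $\mathbb I^{(p)}$, $p\ge0$, with quotients $\Sigma^p(Q^p)_+$. In particular $K^{MW}_*(k)\to\pi_0(\mathbb I)_*$ is onto.

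If a smooth variety $Y$ maps to $Q$, then $\mathcal X\times Y\simeq Y$, so $\mathbb I$ kills all Thom spaces over $Y$. By homotopy purity:

$(*)$ *Removing from a smooth variety a smooth closed subvariety that maps to $Q$ is an equivalence after smashing with $\mathbb I$.*

**Lemma 2.1.** *If $b\in k^\times$ is a sum of $2^{m+t}$ squares, where $t\ge0$, then $\rho^t[b]=0$ in $\pi_0(\mathbb I)_{t+1}$.*

*Proof.* Let $t=0$ and $U=\{\varphi\ne0\}$. By $(*)$, the inclusion $U\subset\mathbb A^{2^m}\setminus0$ is an $\mathbb I$-equivalence. Any two rational points of $\mathbb A^{2^m}\setminus 0$ are joined by a chain of lines. So all rational points of $U$ define the same map $\mathbf 1\to\mathbb I\wedge U_+$. Composing with $\varphi\colon U\to\mathbb G_m$ gives $[b]=[1]=0$.

For $t>0$ we may assume by induction that $b=b'+b''$ with $b',b''\ne0$ and $\rho^{t-1}[b']=\rho^{t-1}[b'']=0$. We use the Steinberg relation and the identities $[b'/b]=[b']-\langle b'/b\rangle[b]$ and $[b]^2=\rho[b]$. They give
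$$0=\rho^{t-1}[b'/b][b''/b]=\langle b'b''\rangle\rho^t[b].\qquad\square$$

Assume for the rest of this section that $\{-1\}^m\neq0$ in $K^M_*(k)/2$. Put
$$R_*(k)=(K^M_*(k)/2)\big/\operatorname{Ann}(\{-1\}^m).$$
Positive rationals are sums of four squares, so $R_*(\mathbb Q)=\mathbb F_2[\rho]$.

Recall that $\{-1\}^l\{b\}=0$ if and only if $b$ is a sum of $2^l$ squares. So if $s(k)=2^{m+e}$, then
$$\rho^e\ne0,\qquad\rho^{e+1}=0\qquad\text{in }R_*(k).\tag{2.1}$$

Vishik [V, Theorem 3.5] proved that the homotopy ring of $\mathbb I\wedge H\mathbb F_2$ is
$$R_*(k)[r_0,\dots,r_{m-1}]/(r_l^2-\rho r_{l+1}:0\le l\le m-2),$$
with $r_l$ in bidegree $(2^{l+1}-1,2^l-1)$. We need only the following consequence:

**(V)** *For each $n\ge0$, the $R_*(k)$-module $\pi_n(\mathbb I\wedge H\mathbb F_2)_*$ is free of rank one.*

The next proposition is a finite-range version, over any such field, of a computation in [T, §3].

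**Proposition 2.2.** *For $n\le2^m-3$ there are $K^{MW}_*$-linear isomorphisms*
$$\pi_n(\mathbb I\wedge\mathrm{MGL})_w\cong\pi_n(\mathrm{MO})\otimes R_{n+w}(k),$$
*natural in $k$. For $k=\mathbb Q$, real realization sends $z\otimes\rho^l$ to $z$.*

*Proof.* Put $E=\mathbb I\wedge\mathrm{MGL}$. For $0\le l<m$ let $Q_l\subset Q$ be the quadric of $2^l+1$ squares. Its class in the Lazard ring $\mathbb L=\mathrm{MGL}_{2*,*}$ comes from $\mathrm{MGL}_{2*,*}(Q_l)$, so it vanishes in $E$.

We have $[Q_0]=2$. For $l\ge1$ and $d=2^l-1$, the Milnor number of $Q_l$ is $2(d+2-2^d)\equiv2\pmod4$. So we can choose polynomial generators $a_i$ of $\mathbb L_{(2)}$ with $a_{2^l-1}=[Q_l]$ for $1\le l<m$. Let $b_1,\dots,b_p$ be the other generators of degree $\le2^m-2$, and put $B_t=E/(b_1,\dots,b_t)$.

By the Hopkins–Morel–Hoyois theorem [H, Theorem 7.12], $H\mathbb F_2\simeq\mathrm{MGL}_{(2)}/(2,a_1,a_2,\dots)$. Hence
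$$B_p/([Q_0],\dots,[Q_{m-1}])\to\mathbb I\wedge H\mathbb F_2$$
is an isomorphism on $\pi_n$ for $n\le2^m-2$. Since the $[Q_l]$ vanish in $E$, the source is a sum of shifts of $B_p$, one for each subset of $\{0,\dots,m-1\}$. Up to shifts of weight we get
$$\pi_n(\mathbb I\wedge H\mathbb F_2)_*\cong\bigoplus_{0\le n'\le n}\pi_{n'}(B_p)_*\qquad(n\le2^m-2).$$
A cyclic graded $R_*$-module is indecomposable. So (V) gives $\pi_0(B_p)_*=R_*$, and $\pi_n(B_p)_*=0$ for $0<n\le2^m-2$.

We claim that $R_*[b_{t+1},\dots,b_p]\to\bigoplus_n\pi_n(B_t)_*$ is onto for $n\le2^m-2$ and bijective for $n\le2^m-3$. This holds for $t=p$. If it holds for $t+1$, then
$$\pi_{n-|b_{t+1}|}(B_t)_*\xrightarrow{b_{t+1}}\pi_n(B_t)_*\to\pi_n(B_{t+1})_*\to0$$
is exact for $n\le2^m-2$, and the first map is injective for $n\le2^m-3$. The claim for $t$ follows by induction on $n$.

Finally, real realization $\mathbb L\to\pi_*\mathrm{MO}$ is onto, because real projective spaces and Milnor hypersurfaces generate the target. It kills the $[Q_l]$. So $\mathbb F_2[b_1,\dots,b_p]\to\pi_*\mathrm{MO}$ is onto in degrees $\le2^m-2$. It is bijective there by Thom's computation of $\pi_*\mathrm{MO}$. $\square$

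## 3. The level measures Adams filtration

**Theorem 3.1.** *Let $C\in\mathrm{SH}(\mathbb Q)$ be a finite extension of spheres $S^{2n,n}$ with $n\ge-c$, where $c\le2^m-3$. Let $o\in\pi_{-1}(\mathbb I\wedge C)_1$, and let $k$ have level $2^{m+e}$ with $1\le e<\infty$. Then $o$ vanishes over $k$ if and only if $o^{\mathbb R}\in\pi_{-1}(C^{\mathbb R})$ has Adams filtration $>e$.*

*Proof.* For $Z\in\mathrm{SH}(\mathbb Q)$ and a field $F$, let $\Gamma_F^w(Z)$ be the spectrum of maps $\mathbf 1\to\mathbb I\wedge Z\wedge\mathbb G_m^{\wedge w}$ over $F$.

Let $\overline M$ be the fibre of $\mathbf 1\to\mathrm{MGL}$. Then $\Sigma\overline M$ is built from cells $S^{2n,n}$ with $n\ge1$. Put $C_f=C\wedge\overline M^{\wedge f}$. This spectrum is $(-c)$-connective and $(f-c)$-effective.

The realization of the tower $C_\bullet$ is the $\mathrm{MO}$-Adams tower of $C^{\mathbb R}$. It defines the usual Adams filtration, since there are unital maps between $\mathrm{MO}$ and $H\mathbb F_2$ in both directions.

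The layer $C_f/C_{f+1}=\mathrm{MGL}\wedge C_f$ is a sum of spectra $\Sigma^{-f}\Sigma^{2n,n}\mathrm{MGL}$ with $n\ge f-c$. Proposition 2.2 gives
$$\pi_n\Gamma^w_F(C_f/C_{f+1})\cong\pi_n\big((C_f/C_{f+1})^{\mathbb R}\big)\otimes R_{n+f+w}(F)\qquad(n\le0)\tag{3.1}$$
for $F=\mathbb Q$ and $F=k$. Fix $g\ge e+1$.

*Step 1: the computation over $\mathbb Q$.* Suppose $f+w\ge1$. By (3.1), realization on the $f$-th layer is bijective on $\pi_0$ and $\pi_{-1}$, and injective on $\pi_{-2}$. So its cofibre has $\pi_0=\pi_{-1}=0$. This condition is stable under extensions. Hence
$$\pi_{-1}\Gamma^w_{\mathbb Q}(C_f/C_g)\xrightarrow{\ \cong\ }\pi_{-1}\big((C_f/C_g)^{\mathbb R}\big)\qquad(f+w\ge1,\ f\le g).\tag{3.2}$$
Formula (3.1) also gives $\pi_{-1}\Gamma_{\mathbb Q}^{-e}(C/C_{e+1})=0$. So $\pi_{-1}\Gamma^{-e}_{\mathbb Q}(C_{e+1}/C_g)$ maps onto $\pi_{-1}\Gamma^{-e}_{\mathbb Q}(C/C_g)$.

Apply (3.2) with $(f,w)=(0,1)$ and $(f,w)=(e+1,-e)$. It identifies the subgroup
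$$\rho^{e+1}\,\pi_{-1}\Gamma^{-e}_{\mathbb Q}(C/C_g)\ \subset\ \pi_{-1}\Gamma^1_{\mathbb Q}(C/C_g)\tag{3.3}$$
with the image of $\pi_{-1}((C_{e+1}/C_g)^{\mathbb R})$ in $\pi_{-1}((C/C_g)^{\mathbb R})$. Thus the image of $o$ lies in (3.3) if and only if $o^{\mathbb R}$ has filtration $>e$.

*Step 2: the subgroup (3.3) is the kernel of base change to $k$.* Since $\rho$ is nilpotent on $R_*(k)$, there is a homogeneous Jordan decomposition
$$R_*(k)=\bigoplus_\lambda\mathbb F_2[\rho]/(\rho^{t_\lambda})\cdot\bar a_\lambda,\qquad\bar a_\lambda\in R_{d_\lambda}(k).$$
As $R_0=\mathbb F_2$, one generator is $1$. Its exponent is $e+1$, by (2.1).

Each $\bar a_\lambda$ has a lift $a_\lambda\in\pi_0(\mathbb I)_{d_\lambda}$ with $\rho^{t_\lambda}a_\lambda=0$. There are two cases.

* If $t_\lambda=e+1$, any lift works, because $\rho^e[-1]=0$ by Lemma 2.1. We lift $1$ to $1$.
* If $t=t_\lambda\le e$, then $\bar a_\lambda$ is represented by an element annihilating the nonzero symbol $\{-1\}^{m+t}$. By Orlov–Vishik–Voevodsky [OVV, §3], the annihilator of a nonzero symbol is generated in degree one. So $\bar a_\lambda$ is a sum of symbols $\{b_1,\dots,b_d\}$ in which $b_1$ is a sum of $2^{m+t}$ squares. Lift each to $[b_1]\cdots[b_d]$ and apply Lemma 2.1.

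Choose nullhomotopies of the $\rho^{t_\lambda}a_\lambda$. Base change followed by multiplication by the $a_\lambda$ gives a natural transformation of exact functors
$$\Phi\colon\bigoplus_\lambda\operatorname{cofib}\Big(\Gamma_{\mathbb Q}^{1-d_\lambda-t_\lambda}(Z)\xrightarrow{\rho^{t_\lambda}}\Gamma_{\mathbb Q}^{1-d_\lambda}(Z)\Big)\longrightarrow\Gamma^1_k(Z).$$
For $Z=C_f/C_{f+1}$, formula (3.1) shows that $\Phi$ is bijective on $\pi_n$ for all $n\le0$. Here we use that $\rho$ is injective on $R_*(\mathbb Q)$.

It follows that for $Z=C/C_g$ the cofibre of $\Phi$ has no homotopy in degrees $\le0$. So $\Phi$ is bijective on $\pi_{-1}$. Its injectivity on the summand with $a_\lambda=1$ proves Step 2.

*Step 3: conclusion.* If $o$ vanishes over $k$, Steps 1 and 2 show that $o^{\mathbb R}$ has filtration $>e$.

Conversely, assume that $o^{\mathbb R}$ has filtration $>e$. Replace $k$ by a finitely generated subfield of the same level. This field is not formally real, so it has finite cohomological dimension. By Steps 1 and 2, $o_k$ lifts to $\pi_{-1}(\mathbb I\wedge C_g)_1$ for every $g$.

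All the $C_g$ are $(-c)$-connective. So none of these groups changes if $\mathbb I$ is replaced by $\mathbb I^{(p)}$, for one fixed large $p$. The spectrum $\mathbb I^{(p)}\wedge C_g$ is $(g-c)$-effective. Therefore $o_k$ lies in every term of the slice filtration of $\pi_{-1}(\mathbb I^{(p)}\wedge C)_1$.

We now use Levine's convergence theorem [Le, Theorem 4]. Over a field of characteristic zero and finite cohomological dimension, the slice filtration on each homotopy group is eventually zero, for every object of the thick subcategory generated by Tate twists of smooth projective varieties. This applies to $\mathbb I^{(p)}\wedge C$, so $o_k=0$. $\square$

## 4. The obstruction to vector fields

Write $X=S^{N-1}$, and let $\iota\colon X\to\mathbb A^N\setminus0\simeq S^{2N-1,N}$ be the inclusion.

### 4.1. The sphere after isotropic localization

Let $z=(0,\dots,0,1)\in X$. Stereographic projection gives
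$$X\setminus\{x_N=1\}\cong\mathbb A^{N-1}\setminus\{1+\textstyle\sum y_i^2=0\}.$$
The varieties $(X\cap\{x_N=1\})\setminus z$ and $\{1+\sum y_i^2=0\}$ are smooth and map to $Q$. By $(*)$, $X\setminus z$ is $\mathbb I$-equivalent to a point. Purity at $z$ now gives, for every $1$-connective $G$,
$$[X_+,\mathbb I\wedge G]\cong[S^{2N-2,N-1},\mathbb I\wedge G].\tag{4.1}$$

In particular, a morphism $u\colon X_k\to\mathbb A^N\setminus0$ has a *degree* $\deg u\in\pi_0(\mathbb I)_1$. Over $\mathbb Q$ this group is generated by the symbols $[b]$. By Lemma 2.1, $[b]=0$ and $[-b]=\rho$ for $b>0$. Hence over $\mathbb Q$
$$\deg u=\pm(\text{topological degree of }u\text{ on real points})\cdot\rho,\qquad\deg\iota=\pm\rho.\tag{4.2}$$

**Lemma 4.1.** *If $G\in\mathrm{SH}(k)$ is $2^{m-1}$-connective, then $[X_+,G]\to[X_+,\mathbb I\wedge G]$ is injective.*

*Proof.* Put $G'=D(X_+)\wedge G$. It suffices to show that $\pi_0(\mathcal X_+\wedge G')_0=0$.

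First we show that $G'$ is $1$-connective over any field $F$ with $Q(F)\ne\emptyset$. Over $F$ the Pfister form $\varphi$ is hyperbolic. So its $N$-dimensional subform has Witt index at least $i=N-2^{m-1}$. Thus $X_F$ has an equation
$$u_1v_1+\dots+u_iv_i+q'=1,$$
where $q'$ is a form in $N-2i$ further variables.

The open set $\{u\ne0\}$ is $\mathbb A^1$-equivalent to $\mathbb A^i\setminus0$. Its complement is $\mathbb A^i\times X'$, where $X'=\{q'=1\}$, and has trivial normal bundle. So there is a cofibre sequence
$$(\mathbb A^i\setminus0)_+\to X_+\to\Sigma^{2i,i}X'_+.$$
Both $i-1$ and $i+\dim X'$ are at most $2^{m-1}-1$. Hence $D(X_+)$ is $(1-2^{m-1})$-connective over $F$, and $G'$ is $1$-connective over $F$.

Now let $Y=Q^p$ with $p\ge1$. By Atiyah duality, $\pi_n(Y_+\wedge G')_0$ is a twisted cohomology group of $Y$. The terms of its coniveau spectral sequence are the groups $\pi_{n-d}(G'_{k(y)})_d$, for points $y\in Y$ of dimension $d\ge0$. They vanish for $n\le0$. The skeletal filtration of $\mathcal X$ finishes the proof. $\square$

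### 4.2. Stabilizing Stiefel varieties

Let $V_r\subset M_r=\mathbb A^{N\times r}$ be the variety of matrices of rank $r$, pointed by the first $r$ standard basis vectors. Let $p\colon\mathbb P^{r-1}\to\operatorname{Spec}k$ be the structure map and put $\mathcal E=\mathcal O(1)^N$. Define
$$D_r=p_*\Sigma^{\mathcal E}\mathbf 1 .$$
This is the dual of the Thom spectrum of $-\mathcal E$.

The section $(t,A)\mapsto At$ of $\mathcal E$ over $\mathbb P^{r-1}\times M_r$ does not vanish on $\mathbb P^{r-1}\times V_r$. It therefore gives a map $\Sigma V_r\simeq M_r/V_r\to D_r$, and hence
$$h_r\colon V_r\to W_r:=\Omega^\infty\Sigma^{-1}D_r.$$
These maps are compatible with forgetting the last column and restricting to $\mathbb P^{r-2}=\{t_r=0\}$. The map $h_1$ is the stabilization map of $\mathbb A^N\setminus0$.

**Lemma 4.2.** *Put $a=N-r+1$. The fibre of $D_r\to D_{r-1}$ is $S^{2a,a}$. If $a\ge3$, the fibre of $h_r$ is $(2a-3)$-connective.*

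*Proof.* The complement of the point $[0:\dots:0:1]$ is a line bundle over $\mathbb P^{r-2}$. So the fibre of $D_r\to D_{r-1}$ is the spectrum of sections supported at that point. It is the internal mapping spectrum from $S^{2r-2,r-1}$ to $S^{2N,N}$, which is $S^{2a,a}$.

The fibre of the $\mathbb A^1$-fibration $V_r\to V_{r-1}$ is $\mathbb A^N\setminus\mathbb A^{r-1}$. It is equivalent to $\mathbb A^a\setminus0$, where $\mathbb A^a$ is spanned by the last $a$ basis vectors. In the chart $t_r=1$, our section restricts on $\mathbb A^{r-1}\times\mathbb A^a$ to the identity of $\mathbb A^N$. So the map on fibres induced by $h_r$ is the stabilization map
$$S^{2a-1,a}\to\Omega^\infty\Sigma^\infty S^{2a-1,a}.$$

By [ABH, Theorem 1], for $a\ge3$ the fibre of $S^{2a-1,a}\to\Omega^{2,1}S^{2a+1,a+1}$ is weakly $S^{4a-3,2a}$-cellular. In particular it is $(2a-3)$-connective. The functor $\Omega^{2,1}$ lowers connectivity by at most one, so the same bound holds for the full stabilization map. Now use induction on $r$. $\square$

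Put $C(r)=\Sigma^{-2N,-N}\operatorname{fib}(D_r\to D_1)$. It has one cell $S^{-2n,-n}$ for each $1\le n\le r-1$. The composite
$$\omega_r\colon X_+\xrightarrow{\ \iota\ }\Sigma^{-1}D_1\to\Sigma^{2N,N}C(r)$$
is the obstruction to lifting $\iota$ stably to $\Sigma^{-1}D_r$. By (4.1) it defines a class over $\mathbb Q$,
$$o_r\in\pi_{-1}(\mathbb I\wedge C(r))_1.$$

Let $L$ be the real Hopf line bundle. The stable tangent bundle of $\mathbb{RP}^{r-1}$ is $rL-1$. So Atiyah duality [At] gives
$$D_r^{\mathbb R}\simeq(\mathbb{RP}^{r-1})^{(N-r)L+1}\simeq\Sigma\,\mathbb{RP}^{N-1}/\mathbb{RP}^{N-r-1}.$$
Under this equivalence, $D_r^{\mathbb R}\to D_1^{\mathbb R}$ is the collapse to the top cell. On real points, $\iota$ is a homotopy equivalence. Therefore
$$o_r^{\mathbb R}=\pm\partial_{N,r}.\tag{4.3}$$

**Proposition 4.3.** *Let $2\le r\le N$. If $X_k$ has $r-1$ independent vector fields, then $o_r$ vanishes over $k$. The converse holds if $r\le N/2$ and $r-1\le N-2^{m-1}$.*

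*Proof.* The position vector and $r-1$ independent vector fields form a lift of $\iota$ to $V_r$. Composing with $h_r$ shows that $\omega_r=0$.

Conversely, suppose that $o_r$ vanishes over $k$. The spectrum $\Sigma^{2N,N}C(r)$ is $(N-r+1)$-connective, and $N-r+1\ge2^{m-1}$. So Lemma 4.1 gives $\omega_r=0$. Hence $h_1\iota$ lifts to $W_r$.

Since $r\le N/2$, Lemma 4.2 shows that the fibre of $h_r$ is $(N-1)$-connective. The Nisnevich homotopy dimension of $X$ is at most $N-1$. So our map lifts further to a map $u\colon X\to V_r$ in the motivic homotopy category. The fibre of $h_1$ is $N$-connective, so the composite of $u$ with $V_r\to V_1$ is homotopic to $\iota$.

The tangent bundle $T_X$ is the pullback along $\iota$ of the tautological quotient bundle of rank $N-1$ on $V_1$. On $V_r$ that bundle has a trivial subbundle of rank $r-1$. So the classifying map of $T_X$ factors through $B\mathrm{GL}_{N-r}$ up to $\mathbb A^1$-homotopy. Vector bundles on smooth affine varieties are classified by $\mathbb A^1$-homotopy classes [Mo, AHW]. Thus $T_X\cong T'\oplus\mathcal O^{r-1}$. $\square$

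## 5. Proof of Theorem B

This section is independent of the previous ones.

Let $\xi$ be a virtual bundle of rank zero on $P=\mathbb{RP}^c$. Call $\xi$ *$e$-good* if its Thom class $U\in H_0(D(P^\xi);\mathbb F_2)$ survives to $E_{e+1}$ in the Adams spectral sequence of $D(P^\xi)$.

Let $\overline H$ be the fibre of $S^0\to H\mathbb F_2$, and put $T_f=\operatorname{cofib}(\overline H^{\wedge f}\to S^0)$. Then $\xi$ is $e$-good exactly when $U$ lifts to $T_{e+1}^0(P^\xi)$. Since $\pi_0T_{e+1}=\mathbb Z/2^{e+1}$, a lift can be scaled to restrict to $1$ on the bottom cell. So $\xi$ is $e$-good exactly when the attaching map of the top cell of $D(P^\xi)$ has filtration $>e$.

For $\xi=N(1-L)$ and $c<N$, that attaching map is $\partial_{N,c+1}$, as in §4.2. A bundle is $1$-good exactly when its total Stiefel–Whitney class is $1$. For $N(1-L)$ this means $c<2^j$. Therefore
$$\sigma_e(N)=\min\{c:\ N(1-L)\text{ is not }e\text{-good on }\mathbb{RP}^c\},\qquad\sigma_1(N)=2^j .$$
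Clearly $\sigma_e(N)$ is non-increasing in $e$ and is at least $RH(N)$.

### 5.1. The lower bound

**Lemma 5.1.** *If $\xi$ is $e$-good, with $e\ge1$, then $2\xi$ is $(e+1)$-good.*

*Proof.* Let $\Delta\colon D(P^\xi)\wedge D(P^\xi)\to D(P^{2\xi})$ be dual to the Thom diagonal, and let $\tau$ be the switch map. The maps $\Delta$ and $\Delta\tau$ agree on mod 2 homology. So they agree on $E_2$ and on all later pages. By the Leibniz rule,
$$d_{e+1}\Delta_*(U\otimes U)=\Delta_*(1+\tau_*)(d_{e+1}U\otimes U)=0.\qquad\square$$

For $e\le j+1$, the bundle $2^{1-e}N(1-L)$ is $1$-good when $c<2^{j-e+1}$. Applying the lemma $e-1$ times gives $\sigma_e(N)\ge2^{j-e+1}$. Hence $\sigma_e(N)\ge\mu$ for all $e$.

### 5.2. Proof of (3)

Put $i=2^{j-e}\ge2e$, $d=i+e-1$, $P=\mathbb{RP}^{2d}$ and $\xi=N(1-L)$. We assume that $\xi$ is $e$-good and derive a contradiction. The argument uses the filtration of the algebraic Novikov spectral sequence. For the standard facts about $BP$, see [R].

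*Filtrations.* Let $\mathfrak m=(2,v_1,v_2,\dots)\subset BP_*$. Put
$$M=\widetilde{BP}{}^*(P)=x\cdot BP^*[x]/([2](x),x^{d+1}),$$
and let $M'=M[t_1,t_2,\dots]$ be the reduced $BP\wedge BP$-cohomology of $P$. Both are finite in each degree. We regard the left unit as the inclusion $M\subset M'$, and write $\eta_R$ for the right unit.

By change of rings, the Adams $E_2$-term for $M$ is Ext over the exterior algebra on the Milnor primitives. These map the odd part of $\widetilde H^*(P)$ to the even part and kill the even part. The resulting connecting map of free $\mathbb F_2[v_0,v_1,\dots]$-modules is triangular with $v_0$ on the diagonal. It is therefore injective, and
$$E_2=x\cdot\mathbb F_2[v_0,v_1,\dots][x]\Big/\Big(\sum_{l\ge0}v_lx^{2^l},\ x^{d+1}\Big).$$
This is concentrated in even degrees and is generated in filtration zero. So the spectral sequence collapses, the Adams filtration on $M$ is the $\mathfrak m$-adic filtration, and $\operatorname{gr}M=E_2$. The same holds for $M'$.

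Note that $\operatorname{gr}M$ is free over $\mathbb F_2[v_1,v_2,\dots]$ on $x,\dots,x^d$, and that $v_0x=v_1x^2+v_2x^4+\cdots$.

*A coboundary equation.* Since $2L=L\otimes\mathbb C$, the bundle $\xi$ has a $BP$ Thom class $U_{BP}$ with $\eta_RU_{BP}=\theta^{-N/2}U_{BP}$. Here $\eta_R(x)=x\theta(x)$, and $\theta\equiv1+t_1x$ modulo $(2,x^2)$.

Choose $u\in T_{e+1}^0(P^\xi)$ restricting to $1$ on the bottom cell. Then $u-U_{BP}$ is a class in $\pi_0(W\wedge T_{e+1})$, where $W=BP\wedge D(P^\xi/S^0)$. By the Thom isomorphism, $\pi_*W=M$ and the Adams spectral sequence of $W$ collapses at $E_2$.

So every class in $\pi_0(W\wedge T_{e+1})$ agrees in $\pi_0(W\wedge T_e)$ with a class from $\pi_0W$. Indeed, a leading term in filtration $<e$ is a $d_1$-cycle, hence a permanent cycle, and can be subtracted off.

We obtain $y\in M$ of degree zero with $(1+y)U_{BP}=u$ in $(BP\wedge T_e)^0(P^\xi)$. The two unit maps agree on $u$. Therefore
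$$\theta^{-N/2}(1+\eta_Ry)-(1+y)\in\mathfrak m^eM'.\tag{5.1}$$

Since $d<2i$, we have $\theta^i\equiv1+t_1^ix^i$ modulo $\mathfrak mM'$. Squaring $e-1$ times, and then taking an odd power, gives
$$\theta^{-N/2}\equiv1+2^{e-1}t_1^ix^i\pmod{\mathfrak m^eM'}.$$
For degree reasons $y\in\mathfrak mM$. So (5.1) becomes
$$\eta_Ry-y\equiv2^{e-1}t_1^ix^i\pmod{\mathfrak m^eM'}.\tag{5.2}$$
The right side represents the nonzero class $v_1^{e-1}t_1^ix^d\in\operatorname{gr}^{e-1}M'$.

*The equation has no solution.* Write $[2](x)=x\langle2\rangle(x)$, and put $\kappa=\langle2\rangle(x)-2\in M$. It has degree zero and leading term $v_1x$. As power series,
$$\eta_R\langle2\rangle(x)=\langle2\rangle(x)\,\theta([2](x))/\theta(x).$$
Since $x\langle2\rangle(x)=0$ on $P$, we get $\eta_R\kappa=\kappa$.

Any degree zero solution $y$ of (5.2) has $\mathfrak m$-adic filtration $f$ with $1\le f\le e-1$. Write its class in $\operatorname{gr}^fM$ as $y_lx^l$ plus higher powers of $x$. Here $y_l\ne0$ is a homogeneous polynomial of degree $f$ in $v_1,v_2,\dots$. Choose the solution so that $(f,l)$ is lexicographically maximal.

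On the associated graded, modulo $v_0$, we have $\eta_Rv_a=\sum_{b=1}^av_bt_{a-b}^{2^b}$. Compare coefficients of $x^l$ in (5.2), and then set $v_1=1$ and $v_2=v_3=\dots=0$. This gives
$$y_l(1,t_1^2,t_2^2,\dots)-y_l(1,0,0,\dots)=\begin{cases}t_1^i&\text{if }(f,l)=(e-1,d),\\0&\text{otherwise.}\end{cases}$$

In the first case, $y_l$ has a monomial divisible by $v_2^{i/2}$. Then $e-1\ge i/2$, contrary to $i\ge2e$.

In the second case $y_l=v_1^f$, and $l=f$ because $y$ has degree zero. Then $y-\kappa^f$ is a solution with larger $(f,l)$, which is again a contradiction.

Hence $\sigma_e(N)\le2d=2^{j-e+1}+2e-2$. $\square$

### 5.3. The remaining assertions

*The value of $\sigma_2$.* For $j\ge4$ we now know that $2^{j-1}\le\sigma_2(N)\le2^{j-1}+2<2^j$. It suffices to show that $c=\sigma_2(N)$ is odd.

The class $d_2U$ for $\mathbb{RP}^c$ is nonzero, and it vanishes for $\mathbb{RP}^{c-1}$. So it comes from $\mathrm{Ext}^2$ of the bottom cell of $D(P^\xi)$, in stem $c-1$. Suppose $c$ is even. In odd stems, $\mathrm{Ext}^2$ of the sphere is spanned by the products $h_0h_l$. But the next cell is attached to the bottom cell with degree 2, so $h_0$ kills the bottom class. Thus $d_2U=0$, a contradiction.

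*Proof of (4).* For $j\le3$ we have $\sigma_1(N)=2^j=RH(N)$. Let $j\ge4$ and $c=RH(N)$.

The map $\partial_{N,c+1}$ is nonzero by [A1]. It is killed by 2, since $S^{N-1}\to\mathbb{RP}^{N-1}$ has degree 2 on the top cell. So it has finite Adams filtration. It lies $c-1$ stems above the bottom cell of its target.

We use Adams's vanishing theorems [A2, Theorems 1.1 and 2.1] in the following form.

* If the cohomology of a spectrum is free over $\Lambda(Sq^1)$, then for $f\ge1$ the group $\mathrm{Ext}^f$ vanishes fewer than $RH(2^{f-1})$ stems above the bottom cell.
* For the sphere, $\mathrm{Ext}^f$ vanishes in stem $8a>0$ when $f>4a$.

If $c$ is even, the target has $\Lambda(Sq^1)$-free cohomology. So $\partial_{N,c+1}$ has filtration $\le j$.

If $c$ is odd, then $j=4a$ and $c=8a+1$. Apply the second statement to the bottom cell and the first to the quotient by it. Again the filtration is at most $j$. So $\sigma_e(N)=RH(N)$ for $e\ge j$.

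*The upper bound in (2).* We may assume $j\ge4$. Let $e_0$ be the largest integer with $2e_0\le2^{j-e_0}$, so that $1\le e_0<j$. For $e\le e_0$, (3) gives $\sigma_e(N)\le\frac32\cdot2^{j-e+1}$.

By maximality, $2^{j-e_0+1}<8(e_0+1)$. So for $e>e_0$,
$$\sigma_e(N)\le\sigma_{e_0}(N)<10e_0+6<10j\le5RH(N).$$
This completes the proof of Theorem B. $\square$

## 6. Proofs of Theorems A and C

**Proof of Theorem A.** By Theorem 3.1 and (4.3), for $2\le r\le\min(N,2^m-2)$ we have
$$o_r\text{ vanishes over }k\iff r\le\sigma_e(N).\tag{6.1}$$

Suppose $N$ is not a power of 2. Then $2^j\le N/3$ and $2^j\le2^{m-2}\le2^m-3$. Also $2^j$ divides the positive integer $N-2^{m-1}$. Since $\sigma_e(N)\le2^j$, we may apply (6.1) and Proposition 4.3 as follows.

* Taking $r=\sigma_e(N)+1$ shows that there are at most $\sigma_e(N)-1$ independent fields.
* Taking $r=\sigma_e(N)$, when this is at least 2, produces $\sigma_e(N)-1$ independent fields.

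Suppose $N=2^m$. The lower bound follows in the same way, with $r=\min(\sigma_e(N),N/2)$. The upper bound is trivial if $\sigma_e(N)=N$. Otherwise Theorem B gives $N\ge16$, $e\ge2$ and $\sigma_e(N)\le N/2+1\le N-3$. So (6.1) applies to $r=\sigma_e(N)+1$. $\square$

**Proof of Theorem C.** Put $N=n+1$. For $N=2,4,8$ the Hurwitz–Radon fields trivialize the tangent bundle. So let $N\ge3$ and $N\ne4,8$.

The condition $s(k)\le2n+1$ is equivalent to $e\le0$. In that case the sphere is parallelizable by [AF], applied to the prime field if the characteristic is positive. If $e=\infty$, it is not parallelizable by [A1]. If $1\le e<\infty$ and $N$ is not a power of 2, the span is at most $2^j-1<n$ by Theorems A and B.

It remains to treat $N=2^m\ge16$ with $1\le e<\infty$. The case $e=1$ lies outside the stable range, so we use $K$-theory.

*The group $K_1(X_k)$.* Let $\overline X$ be the projective closure of $X$, so that $\overline X\setminus X=Q$. As $8\mid N$, the even Clifford algebras of both quadrics are split over $\mathbb Q$. By Swan's theorem [S], $K_*(Y_F)=K_0(Y)\otimes K_*(F)$ for $Y=\overline X$ or $Q$, and for every field $F\supset\mathbb Q$.

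By localization, $K_0(X_F)$ is independent of $F$. It equals $\mathbb Z$, because $X_{\mathbb C}\simeq\mathbb A^{N/2}\setminus0$. Localization then gives a natural exact sequence
$$F^\times\to K_1(X_F)\to\ker\big(K_0(Q)\to K_0(\overline X)\big)\to0.$$
So $K_1(X_k)$ is generated by $k^\times$ and the image of $K_1(X_{\mathbb Q})$.

*A Chern class.* For $F=\mathbb Q$ or $k$, the $N$-th Chern class and (4.1) give a natural homomorphism
$$\gamma_F\colon K_1(X_F)\to H^{2N-1,N}(X_F;\mathbb F_2)\to\pi_0(\mathbb I\wedge H\mathbb F_2)_1=R_1(F).$$
Let $g\in\mathrm{GL}_N(F[X])$. Its Chern class is the Euler class of the rank $N$ bundle on the suspension of $X$ with clutching function $g$. This is the pullback of the fundamental class of $\mathbb A^N\setminus0$ along the first column $g_1$. Hence $\gamma_F(g)$ is the image of $\deg g_1$ in $R_1(F)$. In particular $\gamma_F$ kills $F^\times$.

Since $\dim X=N-1$, Bass's stability theorem shows that every element of $K_1(X_{\mathbb Q})$ is represented in $\mathrm{GL}_N(\mathbb Q[X])$. By the Bott–Milnor–Kervaire theorem [BM, K], the first column of any continuous map $S^{N-1}\to\mathrm{GL}_N(\mathbb R)$ has even degree. So (4.2) gives $\gamma_{\mathbb Q}=0$. Therefore $\gamma_k=0$.

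A trivialization of the tangent bundle over $k$ would give a matrix $g$ with $g_1=\iota$. Then $\gamma_k(g)=\rho$, which is nonzero by (2.1). This is a contradiction. $\square$
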